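# The spinor L-function of Siegel cusp forms of genus four, five and six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the completed spinor L-function of every scalar-valued cuspidal Siegel eigenform of level one and genus $n=4,5,6$ is meromorphic, has finitely many poles, and satisfies the expected functional equation. The same holds for vector-valued forms of cohomological weight. For tempered forms the L-function is entire, apart from possible simple poles at $0$ and $1$ in an endoscopic case in genus four. We also prove continuation and a functional equation for cuspidal representations of $\mathrm{GSp}_8$, $\mathrm{GSp}_{10}$ and $\mathrm{GSp}_{12}$ with generic Arthur parameter, over any number field and with any ramification. No Whittaker model is assumed.

## 1. Introduction

Let $F$ be a cuspidal Hecke eigenform for $\mathrm{Sp}_{2n}(\mathbb Z)$ of weight $k_1\ge\dots\ge k_n>n$. It generates a cuspidal representation $\pi_F$ of $\mathrm{PGSp}_{2n}(\mathbb A)$, with Satake parameters $c_p(F)\in\mathrm{Spin}_{2n+1}(\mathbb C)$. Its spinor L-function is the Euler product of degree $2^n$
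$$L(s,F)=\prod_p\det\bigl(1-\mathrm{spin}(c_p(F))p^{-s}\bigr)^{-1}.$$
Put $w_j=k_j-j$ and $w=\sum w_j$. Let $X$ be the multiset of the $2^{n-1}$ integers $w_1\pm w_2\pm\dots\pm w_n$. With $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$, Langlands' recipe gives
$$\Lambda(s,F)=L(s,F)\prod_{x\in X}\Gamma_{\mathbb C}\bigl(s+\tfrac{|x|}2\bigr),\qquad \varepsilon(F)=\prod_{x\in X}i^{1+|x|}.$$
The conjecture of Andrianov and Langlands asserts that $\Lambda(s,F)$ is meromorphic with finitely many poles and satisfies a functional equation. We call $F$ *tempered* if all eigenvalues of all $\mathrm{spin}(c_p(F))$ have absolute value $1$.

### Previous results

Genus one is due to Hecke and genus two to Andrianov [An]. Takloo-Bighash [TB] used the theta correspondence to study the spinor L-function of generic representations of $\mathrm{GSp}_4$. He remarks that holomorphic Siegel forms, which are not generic, are the case of greatest interest.

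In genus three, Asgari and Schmidt [AS] proved meromorphic continuation. Pollack [Po] proved the functional equation under a hypothesis on Fourier coefficients. Chenevier and Gan [CG] settled the conjecture in 2025.

In genus $n\ge4$, the results known to me are of three kinds.

* Bump and Ginzburg [BG] treat globally generic representations of $\mathrm{GSp}_8$ and $\mathrm{GSp}_{10}$. This excludes holomorphic forms.
* Kret and Shin [KS] obtain meromorphic continuation in any genus by potential automorphy, without control of the poles. They assume a Steinberg component, and that the numbers $\pm w_1\pm\dots\pm w_n$ are distinct. The latter fails for every scalar weight, since then $w_1-w_2-w_3+w_4=0$.
* For special lifts, such as Ikeda lifts, there are explicit factorizations [Mu, Sc].

### New results

**Theorem A.** *Let $n\in\{4,5,6\}$ and let $F$ be as above.*

1. *$\Lambda(s,F)$ extends meromorphically to $\mathbb C$ with finitely many poles, and*
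$$\Lambda(s,F)=\varepsilon(F)\Lambda(1-s,F).$$
2. *If $F$ is tempered and $n=5$ or $6$, then $\Lambda(s,F)$ is entire.*
3. *If $F$ is tempered and $n=4$, then $\Lambda(s,F)$ is holomorphic except for possible simple poles at $0$ and $1$. It is entire if the standard L-function of $F$ has no pole at $s=1$.*

There are no cusp forms of scalar weight $k\le n\le6$ [CT, Theorem 2]. So Theorem A covers **all** scalar-valued cuspidal eigenforms of level one in these genera.

In genus five and scalar weight $k\ge10$, the elements of $X$ are odd and exactly five are negative, which gives $\varepsilon(F)=-1$. Hence $L(\frac12,F)=0$ for all such tempered $F$.

A cuspidal representation $\pi$ of $\mathrm{GSp}_{2n}$ has *generic parameter* if the Arthur parameter of its restriction to $\mathrm{Sp}_{2n}$ is an isobaric sum $\phi$ of distinct self-dual cuspidal representations of orthogonal type. This does not require $\pi$ to have a Whittaker model.

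**Theorem B.** *Let $K$ be a number field and $n\in\{4,5,6\}$. Let $\pi$ be a unitary cuspidal representation of $\mathrm{GSp}_{2n}(\mathbb A_K)$ with generic parameter, and $S$ a sufficiently large finite set of places. Then $L^S(s,\pi,\mathrm{spin})$ is meromorphic on $\mathbb C$, has finitely many poles in $\Re s\ge\frac12$, and satisfies*
$$L^S(s,\pi,\mathrm{spin})=\prod_{v\in S}\gamma_v(s)\cdot L^S(1-s,\pi^\vee,\mathrm{spin}).$$
*Here $\gamma_v$ is a rational function of $q_v^{-s}$ for finite $v$, and the $\gamma$-factor of a $2^n$-dimensional representation of the Weil group for infinite $v$.*

### Method

We replace $\pi$ by a globally generic member of its packet, using the work of Xu [Xu], and take a similitude theta lift to $\mathrm{GSO}_{2n}$ or $\mathrm{GSO}_{2n+2}$. Chenevier and Gan do this for $n=3$ and then apply triality. We use instead the Levi subgroups $D_5\subset E_6$, $D_6\subset E_7$ and $D_7\subset E_8$.

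Two further arguments use Taïbi's Galois representations [Ta].

* To exclude poles, we follow Kim [Ki1] in using the unitarity of residual representations. A prime whose Frobenius is close to complex conjugation gives a principal series that is irreducible along an unbounded ray, and so cannot be unitary there.
* For non-tempered forms, the standard parameter determines $\mathrm{spin}(c_p(F))$ only up to a sign at each prime. We remove the signs using the connectedness of monodromy groups in conductor one. Related arguments appear in [CR, KS, CG, Ta].

Like [CG] and [KS], we rely on Arthur's classification [Ar], whose remaining inputs are supplied by the preprints [AGIKMS] and [HD]. The method ends with $E_8$ and does not treat $n\ge7$.

## 2. Preliminaries

### 2.1. Principal series

We use the following case of Kato's criterion [Ka].

**(K)** Let $G$ be a split reductive $p$-adic group with connected centre, and $\chi$ an unramified character of a maximal split torus. If $\chi\circ\beta^\vee\ne|\cdot|^{\pm1}$ for every root $\beta$, then the normalized principal series $\mathrm{Ind}\,\chi$ is irreducible.

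### 2.2. Families

A *family* $A$ of degree $N$ consists of semisimple conjugacy classes $A_p\subset\mathrm{GL}_N(\mathbb C)$, one for each prime $p$, and a semisimple $N$-dimensional representation $A_\infty$ of $W_{\mathbb R}=\mathbb C^\times\sqcup j\mathbb C^\times$. Sums, tensor products, duals and exterior powers are taken place by place. The shift $A(a)$ is $(p^{-a}A_p;\,A_\infty\otimes|\cdot|^a)$. Put
$$L(s,A)=\prod_p\det(1-A_pp^{-s})^{-1}.$$

A level one automorphic representation $\Sigma$ and a representation $r$ of the dual group give a family $r(\Sigma)$. For $\mathrm{GL}_N$ we identify $\Sigma$ with $\mathrm{std}(\Sigma)$.

For a representation $V$ of $W_{\mathbb R}$, put $\gamma(s,V)=\varepsilon(V)L(1-s,V^\vee)/L(s,V)$, using the standard additive character. For $a\in\frac12\mathbb Z_{\ge0}$, let $I_a$ be the representation induced from the character $(z/|z|)^{2a}$ of $\mathbb C^\times$. It has $L$-factor $\Gamma_{\mathbb C}(s+a)$ and $\varepsilon$-factor $i^{2a+1}$. Define
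$$A(F)=\bigl(\mathrm{spin}(c_p(F));\,V_F\bigr),\qquad V_F=\bigoplus_{x\in X}I_{|x|/2}.$$

Call $A$ **good** if $L(s,A)$ is meromorphic on $\mathbb C$ with finitely many poles and
$$L(s,A)=\gamma(s,A_\infty)L(1-s,A^\vee).$$
Sums and shifts of good families are good. The family $A(F)$ is self-dual, and $L(s,V_F)$ is holomorphic for $\Re s>0$. So Theorem A(1) follows once $A(F)$ is shown to be good.

Call $A$ **arithmetic of parity $e$** if the following holds for every prime $\ell$ and every $\iota:\mathbb C\simeq\overline{\mathbb Q}_\ell$. There is a continuous semisimple $\ell$-adic representation $\rho$ of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, unramified outside $\ell$ and crystalline at $\ell$, such that
$$\rho(\mathrm{Frob}_p)^{ss}\in\iota(p^{e/2}A_p)\quad\text{for all }p\ne\ell.$$
By Tate twisting, only $e$ modulo $2$ matters. Arithmetic families are closed under tensor products, exterior powers, shifts by $\frac12\mathbb Z$, and sums of families of equal parity.

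### 2.3. Known facts in level one

**(F1)** ([Ar], [AMR]; see [CR, Ch. 9] and [CL, §§8.2, 8.5].) The form $F$ has a parameter $\bigoplus_{i=0}^r\pi_i[d_i]$. Each $\pi_i$ is a self-dual level one cuspidal representation of $\mathrm{PGL}_{n_i}$, orthogonal if $d_i$ is odd and symplectic if $d_i$ is even. The family
$$\bigoplus_i\ \bigoplus_{b=0}^{d_i-1}\pi_i\bigl(\tfrac{d_i-1}2-b\bigr)$$
has component $\mathrm{std}(c_p(F))$ at every $p$, and infinitesimal character $\{0,\pm w_1,\dots,\pm w_n\}$. One has $d_0=1$ and $n_0$ odd. For $i\ne0$, $n_i$ is even and $4\mid n_id_i$.

**(F2)** ([Ca], [BLGGT, Theorem 2.1.1]; see [CL, §8.2].) Each $\pi_i$ is tempered at every place. Its archimedean parameter is a sum of distinct $I_a$ with $a>0$, together with one character of order at most two when $i=0$. The family $\pi_i(\frac{d_i-1}2)$ is arithmetic of even parity.

In particular, $F$ is tempered if and only if all $d_i=1$.

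**(F3)** (Taïbi [Ta, Theorem 2].) In every genus, $A(F)$ is arithmetic of parity $w$.

Since $-1\in\mathrm{Sp}_{2n}(\mathbb Z)$, the sum $\sum k_j$ is even. Thus $w\equiv n(n+1)/2\pmod2$, which is **odd for $n=5,6$**.

**(F4)** Let $\tau=\pi_i$ with $d_i$ odd, and put $N=n_i$.

* If $N\ge3$ is odd, $\tau$ is the parameter of an eigenform $F_\tau$ of genus $(N-1)/2$.
* If $N=8$, then $\tau\boxplus1$ is the parameter of an eigenform $F_\tau$ of genus four.
* If $N=4$, then $\tau=f\otimes g$, where $f,g$ are the families of two level one elliptic eigenforms.

The first two statements are cases of the multiplicity formula [CL, Theorem 8.5.2], and $F_\tau$ again satisfies our condition on the weights. In the first case there is no sign condition. In the second, the condition is that $\{1,2,3,4\}$ contain an even number of odd indices, which it does. The third statement is in [CR, Ch. 4].

## 3. Passage to a generic representation of $\mathrm{GSO}$

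All orthogonal groups in this paper are split.

**Proposition 1.** *Let $n\ge2$, and let $\pi$ be a unitary cuspidal representation of $\mathrm{GSp}_{2n}(\mathbb A_K)$ with generic parameter $\phi$. Put $m=n$ if the trivial character is a summand of $\phi$, and $m=n+1$ otherwise.*

*There is a globally generic cuspidal representation $\Sigma$ of $\mathrm{GSO}_{2m}(\mathbb A_K)$, with the same central character as $\pi$, such that for almost all $v$:*

* *if $m=n+1$, then $\mathrm{spin}^{\pm}c(\Sigma_v)=\mathrm{spin}\,c(\pi_v)$ and $\mathrm{std}\,c(\Sigma_v)=\mathrm{std}\,c(\pi_v)\oplus1$;*
* *if $m=n$, then $(\mathrm{spin}^+\oplus\mathrm{spin}^-)\,c(\Sigma_v)=\mathrm{spin}\,c(\pi_v)$ and $\mathrm{std}\,c(\Sigma_v)\oplus1=\mathrm{std}\,c(\pi_v)$.*

*If $\pi=\pi_F$ with $F$ tempered, then $\Sigma$ has level one and is tempered everywhere. The relations above then hold at all primes, and*
$$A(F)=\mathrm{spin}^{\pm}(\Sigma)\ \ (m=n+1),\qquad A(F)=\mathrm{spin}^+(\Sigma)\oplus\mathrm{spin}^-(\Sigma)\ \ (m=n).\tag{1}$$

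*Proof.* **Step 1: a generic member of the packet.** By automorphic descent [GRS2], $\phi$ is the parameter of a globally generic cuspidal representation of $\mathrm{Sp}_{2n}(\mathbb A_K)$. Its central character is determined by $\phi$, so it is the restriction of the central character $\omega_\pi$.

The $\phi$-part of the discrete spectrum of $\mathrm{GSp}_{2n}$ with central character $\omega_\pi$ is induced from the $\phi$-part for $\mathrm{Sp}_{2n}$ [Xu, §1]. It therefore contains a globally generic cuspidal representation $\sigma$.

By [Xu, Theorem 1.1], there is a global packet $\Pi=\bigotimes'\Pi_v$ such that every constituent of this $\phi$-part lies in a twist of $\Pi$ by a quadratic Hecke character. After twisting $\sigma$, we may assume that $\sigma$ and $\pi$ lie in the same packet. Then $\sigma_v\simeq\pi_v$ for almost all $v$.

If $\pi=\pi_F$ with $F$ tempered, this isomorphism holds at every prime $p$. Indeed, $\pi_p$ is a full unitary principal series by (K), so its restriction to $\mathrm{Sp}_{2n}$ contains the whole L-packet of $\phi_p$. Hence $\sigma_p\simeq\pi_p\otimes\eta$ for a character $\eta$. By [Xu, §2.1], a character that carries one member of a local packet into that same packet fixes every member. So $\sigma_p\simeq\pi_p$.

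**Step 2: the global theta lift.** Ginzburg, Rallis and Soudry [GRS1] prove two facts about a globally generic cuspidal representation of $\mathrm{Sp}_{2n}$:

* its theta lift to $\mathrm{SO}_{2n+2}$ has a nonzero Whittaker coefficient;
* so does its theta lift to $\mathrm{SO}_{2n}$, if its partial standard L-function has a pole at $s=1$.

By [JS], such a pole occurs exactly when $1$ is a summand of $\phi$. The similitude theta lift restricts to the usual lift on the isometry groups. So the lift $\Theta$ of $\sigma$ to $\mathrm{GSO}_{2m}$ has a nonzero Whittaker coefficient.

We check that $\Theta$ is cuspidal. Suppose that a cuspidal constituent of $\sigma|_{\mathrm{Sp}_{2n}}$ has its first nonzero lift on $\mathrm O_{2l}$ with $l<m$. That lift is cuspidal [Ra].

If $l<n$, the unramified correspondence [Ra] makes $q_v^{n-l}$ a Satake eigenvalue of $\phi_v$ for almost all $v$. This contradicts the Jacquet–Shalika bound $q_v^{1/2}$. If $l=n$, transfer the lift to $\mathrm{GL}_{2n}$ by [Ar] and apply strong multiplicity one. This shows that $1$ is a summand of $\phi$, contradicting $l<m$.

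By the tower property [Ra], $\Theta$ is cuspidal. Let $\Sigma$ be a globally generic irreducible summand.

Let $V$ be the split quadratic space of dimension $2m$, and put
$$R^0=\{(g,h)\in\mathrm{GSp}_{2n}\times\mathrm{GSO}(V):\nu(g)=\nu(h)\}.$$
Let $\omega$ be the extended Weil representation of $R^0$ on $\mathcal S(V^n)$. We normalize it as in [TB], so that for $g=\mathrm{diag}(a,\nu\,{}^ta^{-1})$,
$$\omega(g,h)f(x)=|\nu|^{-mn/2}|\det a|^m f(h^{-1}xa).\tag{2}$$
The theta integral gives $\mathrm{Hom}_{R^0(K_v)}(\omega,\sigma_v^\vee\otimes\Sigma_v)\ne0$ at every finite place. Pairs of equal scalars act trivially in (2), so $\omega_\Sigma=\omega_\pi$.

**Step 3: unramified places.** We give this computation because it fixes the Satake parameter in $\mathrm{GSpin}$, and not only in $\mathrm{SO}$.

At almost all $v$, and at all primes in the tempered level one case, (K) gives $\sigma_v=\mathrm{Ind}\,\chi$. Here
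$$\chi(g)=\chi_0(\nu)\prod_{i=1}^n\chi_i(a_i)$$
is unramified, and $q_v^{-1/2}<|\chi_i(\varpi_v)|<q_v^{1/2}$ for $i\ge1$.

Let $e_1,\dots,e_m$ span a maximal isotropic subspace of $V$, and let the diagonal torus of $\mathrm{GSO}(V)$ act by $he_i=b_ie_i$. Put
$$\chi'(h)=\chi_0(\nu)\prod_{i=1}^n\chi_i(b_i).$$
By (K), $\mathrm{Ind}\,\chi'$ is also irreducible.

Identify $\{x\in V^n:x_k\in\langle e_1,\dots,e_k\rangle\text{ for all }k\}$ with the space of upper triangular matrices $(x_{ik})$. Put $\mu_i=\chi_i|\cdot|^{m-n-1}$, and define a functional by integrating over this space:
$$\lambda(f)=\int f(x)\prod_i\mu_i(x_{ii})\,dx .$$
Here $\mu_i(t)\,dt$ denotes a nonzero distribution on $K_v$ with the indicated homogeneity. Such a distribution exists for every character, by Tate's thesis.

The functional $\lambda$ is nonzero and invariant under the standard maximal unipotent subgroups of both groups. By (2), the torus of $R^0$ transforms it by the character
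$$|\nu|^{-mn/2}\prod_{i=1}^n|a_i|^{m-i}|b_i|^{n+1-i}\mu_i(b_i/a_i)
=|\nu|^{-mn/2}\prod_{i=1}^n|a_i|^{n+1-i}|b_i|^{m-i}\chi_i(b_i/a_i).$$
The square roots of the two modulus characters are
$$\delta^{1/2}=|\nu|^{-n(n+1)/4}\prod_i|a_i|^{n+1-i},\qquad \delta'^{1/2}=|\nu|^{-m(m-1)/4}\prod_i|b_i|^{m-i}.$$
For $m\in\{n,n+1\}$, the character above is therefore $(\chi^{-1}\delta^{1/2})(g)\,(\chi'\delta'^{1/2})(h)$.

The group $R^0(K_v)$ is transitive on the product of the two flag varieties. Frobenius reciprocity thus gives a nonzero map $\omega\to\sigma_v^\vee\otimes\mathrm{Ind}\,\chi'$.

Howe duality for similitudes ([Ro], with [GT] and [AP]) says that $\sigma_v^\vee$ has at most one irreducible partner on $\mathrm{GO}(V)$. Hence $\Sigma_v\simeq\mathrm{Ind}\,\chi'$, up to conjugation by $\mathrm{GO}(V)$.

The spin eigenvalues of $\sigma_v$ are the numbers $(\chi_0\prod_{i\in J}\chi_i)(\varpi_v)$ for $J\subset\{1,\dots,n\}$. The half-spin eigenvalues of $\mathrm{Ind}\,\chi'$ are given by the same expression, with $J\subset\{1,\dots,m\}$ of fixed parity and $\chi_{n+1}=1$. This proves the stated relations, which are unchanged if the two half-spin representations are exchanged.

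**Step 4: the real place in level one.** Let $\varphi:W_{\mathbb R}\to\mathrm{Spin}_{2m}(\mathbb C)$ be the parameter of $\Sigma_\infty$. Choose a generic cuspidal constituent of $\Sigma|_{\mathrm{SO}_{2m}}$. By strong multiplicity one, its transfer to $\mathrm{GL}_{2m}$ is $\phi$ with the summand $1$ added or removed. The transfer is compatible with archimedean parameters [CKPSS].

By (F2), $\mathrm{std}\circ\varphi$ is therefore $I_{w_1}\oplus\dots\oplus I_{w_n}$, plus two characters of order at most two if $m=n+1$. In particular, $\Sigma_\infty$ is tempered. Since $\mathbb C^\times$ is connected, the archimedean components of the two sides of (1) agree on $\mathbb C^\times$.

Let $\mathrm{Spin}_2\subset\mathrm{Spin}_{2m}$ be the torus belonging to the orthogonal summand $I_{w_1}$. Choose $t\in\mathrm{Spin}_2$ with $t^2=-1$. Then $t$ commutes with $\varphi(\mathbb C^\times)$, and
$$\varphi(j)\,t\,\varphi(j)^{-1}=t^{-1}=-t.$$
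So conjugation by $t$ carries $\varphi$ to $\varphi\otimes\mathrm{sgn}$.

Both sides of (1) are thus invariant under $\otimes\,\mathrm{sgn}$ at infinity. Such a representation $U$ is determined by its restriction to $\mathbb C^\times$, because $U\oplus U\simeq\mathrm{Ind}(U|_{\mathbb C^\times})$. This proves (1). ∎

**Remark 2 (triality, as in [CG]).** Suppose $F$ is tempered and $m=4$. The two half-spin representations are dual to isogenies $\mathrm{SO}_8\to\mathrm{PGSO}_8$. Pull $\Sigma$ back along one of them, choose a generic cuspidal constituent, and transfer it to $\mathrm{GL}_8$. This transfer is compatible with local parameters at every place [CKPSS, Ar]. Hence each family $\mathrm{spin}^\pm(\Sigma)$ is a sum of distinct self-dual level one cuspidal representations of general linear groups.

## 4. Eisenstein series

Let $E$ be a split semisimple group and $P=MN$ a maximal parabolic subgroup. We use the following pairs. In each, $\widehat M$ acts on $\widehat{\mathfrak n}$ as $r_1\oplus r_2$, and the table gives the restrictions to the derived group.

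| $E$ | type of $M$ | $r_1$ | $r_2$ |
|---|---|---|---|
| $D_5$ | $D_4$ | half-spin (8) | $0$ |
| $E_6$ | $D_5$ | half-spin (16) | $0$ |
| $E_7$ | $D_6$ | half-spin (32) | trivial (1) |
| $E_8$ | $D_7$ | half-spin (64) | standard (14) |
| $E_7$ | $D_5\times A_1$ | half-spin $\otimes$ standard (32) | standard of $D_5$ (10) |
| $D_6$ | $A_5$ | $\wedge^2$ (15) | $0$ |
| $E_6$ | $A_5$ | $\wedge^3$ (20) | trivial (1) |

Either half-spin representation can be obtained, by applying a diagram automorphism of $M$.

Let $\Sigma$ be a globally generic unitary cuspidal representation of $M(\mathbb A_K)$. We recall two results.

**(E1)** [Sh2, Theorem 3.5]. Each $L^S(s,\Sigma,r_i)$ is meromorphic, and
$$L^S(s,\Sigma,r_i)=\prod_{v\in S}\gamma(s,\Sigma_v,r_i)\cdot L^S(1-s,\Sigma,r_i^\vee).$$
The local factors are rational in $q_v^{-s}$ at finite places. At infinite places they are the Artin factors of the Langlands parameter.

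**(E2)** (Langlands; see [Sh1], [MW, IV.3] and [Ki1].) Normalize $\Sigma$ to be trivial on the positive real points of the split centre. Put $I(s)=\mathrm{Ind}_P^E(\Sigma\otimes|\tilde\alpha|^s)$, where $\tilde\alpha$ is the fundamental weight attached to $P$. Outside $S$, the global intertwining operator on $I(s)$ contributes the scalar
$$Q(s)=\frac{L^S(s,\Sigma,r_1)\,L^S(2s,\Sigma,r_2)}{L^S(1+s,\Sigma,r_1)\,L^S(1+2s,\Sigma,r_2)}.\tag{3}$$
(In Shahidi's conventions one induces $\Sigma^\vee$ instead. This does not affect what follows.)

The local operators at places in $S$ do not vanish identically at any $s$. So a pole of $Q$ is a pole of the global operator, of at least the same order. In $\Re s>0$ such poles are real and simple. At such a pole $s_0$, the residues of the Eisenstein series form a nonzero square-integrable quotient of $I(s_0)$. There are no such poles if $P$ is not self-associate.

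We shall assume:

**(H)** $L^S(s,\Sigma,r_2)$ has no pole in $\Re s>1$ and no zero in $\Re s\ge1$.

By [JS], (H) holds whenever this function is a product of partial standard L-functions of unitary cuspidal representations of general linear groups.

**Lemma 3.** *Under (H), $L^S(s,\Sigma,r_1)$ has finitely many poles in $\Re s\ge\frac12$.*

*Proof.* After an imaginary shift of $s$, we may assume $\Sigma$ is normalized. The poles of $Q$ in this half-plane are then real and bounded, so they are finite in number. By (3) and (H), any other pole $s_0$ of $L^S(s,\Sigma,r_1)$ in the half-plane forces a pole at $s_0+1$. The Euler product converges for large $\Re s$, and the lemma follows. ∎

**Proof of Theorem B.** Take $\Sigma$ and $m\in\{4,5,6,7\}$ from Proposition 1. Use the row of the table with $M$ of type $D_m$, and take $E$ simply connected, so that $\widehat E$ is adjoint.

Consider the map $\mathrm{Spin}_{2m}\times\mathbb G_m\to\widehat M$ given by $(x,z)\mapsto x\tilde\alpha(z)$. The factor $z$ acts on $r_i$ by $z^i$. So $(-1,-1)$ acts trivially on $\mathrm{Lie}\,\widehat E$, and the map factors through an isogeny $\mathrm{GSpin}_{2m}\to\widehat M$. Under it, $r_1$ pulls back to the chosen half-spin representation.

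Pull $\Sigma$ back along the dual isogeny $M\to\mathrm{GSO}_{2m}$. This preserves cuspidality and Whittaker coefficients, so we may choose a globally generic cuspidal constituent.

Its $r_2$ L-function is $1$ for $m=4,5$. It is $L^S(s,\omega_\pi)$ for $m=6$, and $L^S(s,(\phi\boxplus1)\otimes\omega_\pi)$ for $m=7$. Thus (H) holds. By Proposition 1, $L^S(s,\pi,\mathrm{spin})$ is one of the resulting $r_1$ L-functions, or a product of two of them. Now apply (E1) and Lemma 3. ∎

For level one we take $K=\mathbb Q$, $S=\{\infty\}$ and $E$ **adjoint**. The centre of $M$ is then $\mathbb G_m$. So a representation of $M_{\mathrm{ad}}(\mathbb A)$ is a representation of $M(\mathbb A)$ with trivial central character.

**Proposition 4.** *Let $\Sigma$ be a globally generic cuspidal representation of $M_{\mathrm{ad}}(\mathbb A)$ of level one, tempered at every place and satisfying (H).*

(a) *The family $r_1(\Sigma)$ is good.*

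(b) *For $D_5\subset E_6$, the function $L(s,r_1(\Sigma))$ is holomorphic in $\Re s\ge\frac12$.*

(c) *The same holds in any row, provided that $L(s,r_2(\Sigma))$ has a pole at $s=1$ and that, for some prime $p$, the class $r_1(c(\Sigma_p))$ does not have the eigenvalue $1$.*

*Proof.* (a) The functional equation is (E1). By temperedness, the archimedean L-factor is holomorphic in $\Re s>0$. By Lemma 3, the completed L-function has finitely many poles in $\Re s\ge\frac12$. By complex conjugation, so does its dual. The functional equation then gives finiteness on all of $\mathbb C$. Dividing by gamma factors creates no poles.

(b) The Euler products converge absolutely in $\Re s>1$. So in $\Re s>0$, the product $L(s,r_1(\Sigma))L(2s,r_2(\Sigma))$ has the same poles as $Q$. For $D_5\subset E_6$, the parabolic is not self-associate and $r_2=0$, so (E2) applies.

(c) We first show that $Q$ has no pole $s_0>\frac12$.

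By (K), $\Sigma_p$ is a full unitary principal series. So $I_p(s)$ is an unramified principal series, with Satake parameter $t\,\tilde\alpha(p^{-s})$ where $t$ is compact. A root $\beta$ of $\widehat E$ takes on this parameter the value
$$\beta(t)\,p^{-ls},\qquad l=\langle\beta,\tilde\alpha\rangle\in\{0,\pm1,\pm2\}.$$
For real $s>\frac12$, this value can equal $p^{\pm1}$ only if $s=1$, $l=\pm1$ and $\beta(t)=1$. The roots with $l=1$ are the weights of $r_1$, so the hypothesis on $p$ excludes this. By (K), **$I_p(s)$ is irreducible for every real $s>\frac12$.**

Suppose $Q$ has a pole at $s_0>\frac12$. By (E2), $I_p(s_0)$ is unitarizable, and in particular Hermitian. So its parameter is conjugate to $t\,\tilde\alpha(p^{s_0})$. By uniqueness of the polar decomposition, some Weyl group element fixes $t$ and sends $\tilde\alpha$ to $-\tilde\alpha$.

Hence every $I_p(s)$ with $s>\frac12$ is Hermitian. The intertwining operators, normalized on the spherical vector, give a continuous family of nondegenerate invariant Hermitian forms. On each finite-dimensional space of vectors fixed by a compact open subgroup, the signature is constant in $s$.

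So $I_p(s)$ is unitarizable for all $s>\frac12$. This is impossible: the Satake parameters of unitary spherical representations form a bounded set, while $t\,\tilde\alpha(p^{-s})$ is unbounded as $s\to\infty$.

Thus $L(s,r_1(\Sigma))L(2s,r_2(\Sigma))$ is holomorphic in $\Re s\ge\frac12$, except for at most a simple pole at $\frac12$. The second factor has no zero in this half-plane and does have a pole at $\frac12$. So the first factor is holomorphic there. ∎

## 5. Two consequences of the Galois representations

**Lemma 5.**

(a) *If $A$ is arithmetic of odd parity, there is a prime $p$ such that $A_p$ has no eigenvalue $\pm1$.*

(b) *Let $A$ and $B$ be arithmetic families such that $A_p=\pm B_p$ for every $p$, with sign depending on $p$. Then $A_p=B_p$ for every $p$.*

*Proof.* Fix $\ell$ and $\iota$, and let $N$ be the degree. Let $\kappa$ be the $\ell$-adic character with $\kappa(\mathrm{Frob}_p)=p$. Let $c$ be a complex conjugation, so that $\kappa(c)=-1$.

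(a) The continuous class function
$$g\mapsto\det\bigl(\rho(g)^2-\kappa(g)^e\bigr)$$
takes the value $2^N$ at $c$. By Chebotarev's theorem it is nonzero at some $\mathrm{Frob}_p$ with $p\ne\ell$. Its value there is $\iota\bigl(p^{eN}\det(A_p^2-1)\bigr)$.

(b) Let $\rho,\rho'$ be the Galois representations, with exponents $e,e'$. Since $A_p^2=B_p^2$, Chebotarev's theorem gives
$$\kappa(g)^{-e}\operatorname{tr}\rho(g^2)=\kappa(g)^{-e'}\operatorname{tr}\rho'(g^2)\quad\text{for all }g.$$
Taking $g=c$ shows that $e\equiv e'\pmod2$. We may therefore assume $e=e'$. Then $(\operatorname{tr}\rho)^2=(\operatorname{tr}\rho')^2$ on the Zariski closure $\mathcal G$ of the image of $\rho\oplus\rho'$.

The group $\mathcal G$ is connected. Indeed, a faithful representation of $\mathcal G/\mathcal G^0$ lies in the tensor category generated by $\rho\oplus\rho'$. It is therefore unramified outside $\ell$ and crystalline at $\ell$. Having finite image, it is also unramified at $\ell$. By Minkowski's theorem it is trivial.

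The coordinate ring of $\mathcal G$ is thus a domain, so $\operatorname{tr}\rho=\pm\operatorname{tr}\rho'$ with one fixed sign. Evaluation at the identity shows that the sign is $+$. Hence $\rho\simeq\rho'$, and $A_p=B_p$ for $p\ne\ell$. A second choice of $\ell$ handles the remaining prime. ∎

## 6. Proof of Theorem A for tempered forms

Take $\Sigma$ and $m$ from Proposition 1, and use the row of the table with $M_{\mathrm{ad}}=\mathrm{PGSO}_{2m}$. Then
$$L(s,r_2(\Sigma))=\begin{cases}1&m=4,5,\\ \zeta(s)&m=6,\\ \zeta(s)\prod_iL(s,\pi_i)&m=7.\end{cases}$$
So (H) holds. By (1) and Proposition 4(a), $A(F)$ is good. This proves part (1). By the functional equation, it remains to consider poles in $\Re s\ge\frac12$.

**The cases $n=5,6$.** For $n=5$, (F1) gives $n_0\equiv3\pmod4$, so $1$ is not a summand of the parameter and $m=6$. For $n=6$ we have $m=6$ or $7$. In every case $L(s,r_2(\Sigma))$ has a pole at $s=1$.

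By (F3) and Lemma 5(a), there is a prime $p$ at which $\mathrm{spin}(c_p(F))$ does not have the eigenvalue $1$. By (1), the same is true of both classes $\mathrm{spin}^\pm c(\Sigma_p)$. Proposition 4(c) now proves part (2).

**The case $n=4$.** If the standard L-function has no pole at $1$, then $m=5$, and $\Lambda(s,F)$ is entire by Proposition 4(b).

Otherwise $m=4$. By Remark 2, $\Lambda(s,F)$ is a product of completed standard L-functions of self-dual level one cuspidal representations. These are entire, except for the completed zeta function. The trivial character occurs at most once in each of $\mathrm{spin}^\pm(\Sigma)$.

It cannot occur in both. If it did, both half-spin representations would have a zero weight at infinity. The only elements of $X$ that can vanish are $w_1-w_2-w_3\pm w_4$. These belong to different half-spin representations and cannot vanish together. This proves part (3). ∎

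## 7. Proof of Theorem A for non-tempered forms

Assume now that some $d_i>1$. We construct a good family $B$ with the same Euler factors and the same $\gamma$-factor as $A(F)$.

### 7.1. Factorization of the Satake parameters

A non-tempered summand has dimension at least $4$, and $2n+1\le13$. So every $\pi_i$ with $d_i$ odd has degree $1,3,4,5,7,8$ or $9$. For such $\tau=\pi_i$, use (F4) to define
$$S(\tau)=\begin{cases}1&\text{in degree }1,\\ f\oplus g&\text{in degree }4,\\ A(F_\tau)&\text{otherwise.}\end{cases}$$
For $\tau=\pi_i$ of even degree $N$, put
$$T(\tau,a)=\Bigl(\bigoplus_{b=0}^N\wedge^b\bigl(\tau(a)\bigr)\Bigr)\bigl(-\tfrac{Na}2\bigr).$$
Let $S_i$ be the tensor product of the following factors:

* the families $T(\pi_i,a)$, as $a$ runs over the positive numbers among $\frac{d_i-1}2,\frac{d_i-3}2,\dots$;
* the family $S(\pi_i)$, if $d_i$ is odd.

Put $B=\bigotimes_iS_i$. By (F2) and (F3), $B$ is arithmetic.

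Consider a semisimple special orthogonal matrix with eigenvalues $y_1^{\pm1},\dots,y_l^{\pm1}$, and possibly one further eigenvalue $1$. The spin eigenvalues of either of its lifts are the numbers $\prod y_k^{\pm1/2}$, up to one common sign. In even dimension we mean here the sum of the two half-spin representations. Up to that sign, this construction has three properties.

* It turns orthogonal sums, with at most one odd-dimensional summand, into tensor products.
* It sends $y\oplus y^{-1}$ to $\det(y)^{-1/2}\bigoplus_b\wedge^by$.
* It sends $y\otimes y'$ to $y\oplus y'$, for $y,y'\in\mathrm{SL}_2$.

By (F1), it follows that $B_p=\pm A(F)_p$ for every $p$. Lemma 5(b) gives
$$B_p=A(F)_p\quad\text{for every }p.\tag{4}$$
The same computation in the Lie algebra, where there is no sign ambiguity, shows that $B_\infty$ and $V_F$ have the same infinitesimal character $\{\frac12(\pm w_1\pm\dots\pm w_n)\}$.

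### 7.2. The family $B$ is good

Call a family *standard* if it is a sum of shifts of level one unitary cuspidal representations of groups $\mathrm{GL}_N$. Call it *small* if moreover every $N$ is at most $2$. We use three known results.

* The tensor product of two standard families is good, by Rankin–Selberg theory.
* The tensor product of two small families is standard, by Ramakrishnan [Rk].
* The exterior powers of a level one cuspidal representation of $\mathrm{GL}_4$ are standard, by Kim [Ki2].

They give the following information about the factors $S_i$.

* If $n_id_i=4$, then $S_i$ is small.
* If $n_id_i=8$, then $S_i$ is standard. For $(n_i,d_i)=(8,1),(4,2),(2,4)$, use Remark 2, [Ki2] and [Rk] respectively.
* If $n_0\le7$, then $S_0$ is standard. This is clear for $n_0=1,3$. For $n_0=5$, apply Proposition 1 to $F_{\pi_0}$ and use $\mathrm{PGSO}_6=\mathrm{PGL}_4$. For $n_0=7$, use Remark 2.

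There are now three cases.

**Case $3\le n_0\le7$.** The other summands have total dimension at most $8$. So $\bigotimes_{i\ne0}S_i$ is standard, and $B$ is a tensor product of two standard families.

**Case $n_0=9$.** The parameter is $\pi_0\oplus f[2]$, with $f$ cuspidal on $\mathrm{PGL}_2$. Then
$$B=S_0(\tfrac12)\oplus S_0(-\tfrac12)\oplus(S_0\otimes f).$$
The family $S_0=A(F_{\pi_0})$ is good by §6. By Proposition 1, it equals $\mathrm{spin}^+(\Sigma)$ for a generic cuspidal $\Sigma$ on $\mathrm{PGSO}_{10}$. Apply Proposition 4(a) to $\Sigma\otimes f$ and the row $D_5\times A_1\subset E_7$. The $r_2$ L-function is $\zeta(s)L(s,\pi_0)$, so (H) holds. Hence $S_0\otimes f$ is good.

**Case $n_0=1$.** Here $S_0$ is trivial. If there is no summand of dimension $12$, the dimensions of the other summands are $(4)$, $(8)$, $(4,4)$, $(8,4)$ or $(4,4,4)$. In each case $B$ is a tensor product of two standard families.

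Otherwise the parameter is $1\oplus\pi_1[d_1]$, and there are three possibilities for $(n_1,d_1)$.

* For $(2,6)$, $B$ is a tensor product of three small families.
* For $(4,3)$, $B=S(\pi_1)\otimes T(\pi_1,1)$ is a small family tensored with a standard one.
* For $(6,2)$, $B$ is a sum of shifts of the families $\wedge^b\pi_1\simeq\wedge^{6-b}\pi_1$. These are standard for $b=0,1$. For $b=2,3$ they are good by Proposition 4(a) and the last two rows of the table, where the $r_2$ L-function is $1$ or $\zeta(s)$.

Thus $B$ is good in every case.

### 7.3. The gamma factors

The representations $B_\infty$ and $V_F$ are not isomorphic, but we show that their $\gamma$-factors are equal.

Call a semisimple representation $U$ of $W_{\mathbb R}$ *integral* if $U|_{\mathbb C^\times}$ is a sum of characters $z^a\bar z^b$ with $a,b\in\mathbb Z$. Its infinitesimal character is the multiset of the exponents $a$.

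Let $J_U$ be the composite of $U(j)$ with the operator that acts by $(-1)^a$ on each $z^a\bar z^b$-eigenspace. This involution is compatible with tensor products and exterior powers. On the character $x^a\mathrm{sgn}^\epsilon$ of $W_{\mathbb R}^{ab}=\mathbb R^\times$, it is $(-1)^\epsilon$. On $\mathrm{Ind}(z^a\bar z^b)$, its eigenvalues are $1$ and $-1$.

**Lemma 6.** *Let $U$ be integral, with infinitesimal character $\{a_1,\dots,a_{2N}\}$ and $\operatorname{tr}J_U=0$. Then*
$$\gamma(s,U)=\Bigl(\frac{2i}{\sin\pi s}\Bigr)^N\prod_{k=1}^{2N}\frac{i^{a_k}}{\Gamma_{\mathbb C}(s+a_k)}.$$

*Proof.* The reflection and duplication formulas give
$$\gamma(s,x^a\mathrm{sgn}^\epsilon)=\frac{i^{a+\epsilon}}{\Gamma_{\mathbb C}(s+a)\cos\frac{\pi(s-\epsilon)}2},\qquad
\gamma\bigl(s,\mathrm{Ind}(z^a\bar z^b)\bigr)=\frac{2\,i^{a+b+1}}{\Gamma_{\mathbb C}(s+a)\Gamma_{\mathbb C}(s+b)\sin\pi s}.$$
Since $\operatorname{tr}J_U=0$, equally many one-dimensional summands of $U$ have $\epsilon=0$ and $\epsilon=1$. Multiplying over the irreducible summands gives the result. ∎

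The representations $V_F\otimes|\cdot|^{w/2}$ and $B_\infty\otimes|\cdot|^{w/2}$ are integral and have the same infinitesimal character. The first is a sum of induced representations, so its involution has trace zero.

Since some $d_i>1$, the second has the form $\bigl(\bigoplus_b\wedge^bU\bigr)\otimes U'$. Here $U=\pi_i(\frac{d_i-1}2)_\infty$, and both $U$ and $U'$ are integral. By (F2), $U$ is a sum of induced representations, so $-1$ is an eigenvalue of $J_U$. The trace of the involution is therefore
$$\det(1+J_U)\cdot\operatorname{tr}J_{U'}=0.$$

Lemma 6 gives $\gamma(s,B_\infty)=\gamma(s,V_F)$. Together with (4) and §7.2, this shows that $A(F)$ is good. The proof of Theorem A is complete. ∎
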